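\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\re}{Re}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}

\begin{document}
\title[Yau's Pinching Problem]{Transgression and Yau's Pinching Problem in All Large Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every sufficiently large dimension $n$, odd or even, a closed simply connected manifold with $\sec\geq1$ and $\scal\leq n(n+2)$ is homeomorphic to a sphere or isometric to a complex projective space. This answers Yau's pinching problem, in its form with constant bounds, in these dimensions. The main ingredient is a lower volume bound in odd dimensions, which comes from Chern's transgression form and a sharp inequality for Pfaffians.
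\end{abstract}

\maketitle

\section{Introduction}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq4$, with sectional curvature $\sec$ and scalar curvature $\scal$. By the theorem of Berger and Klingenberg, if $M$ is simply connected and $1\leq\sec<4$, then $M$ is homeomorphic to $S^n$. Yau \cite[Problem 12]{Yau} asked whether the upper bound on $\sec$ can be traded for an upper bound on $\scal$. The Fubini--Study metric on $\mathbb{CP}^{n/2}$ with $1\leq\sec\leq4$ has $\scal=n(n+2)$, and this leads to the condition
\begin{equation}\label{eqn:yau}
\sec\geq1\qquad\text{and}\qquad\scal\leq n(n+2).
\end{equation}
Up to scaling, \eqref{eqn:yau} says that $\min_M\sec\geq\frac{n-1}{n+2}\max_MS_0>0$, where $S_0=\frac{\scal}{n(n-1)}$ is the normalized scalar curvature.

We write the curvature tensor as $R=I+E$, where $I_{ijkl}=\delta_{ik}\delta_{jl}-\delta_{il}\delta_{jk}$. Then \eqref{eqn:yau} means that $E$ has nonnegative sectional curvature and scalar curvature at most $3n$. Individual sectional curvatures of $M$ may be as large as $1+\frac{3n}2$. We prove the following sphere theorem.

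\begin{theorem}\label{thm}
There is an integer $n_0$ with the following property. Let $(M,g)$ be a closed simply connected Riemannian manifold of dimension $n\geq n_0$ satisfying \eqref{eqn:yau}. Then $M$ is homeomorphic to $S^n$, or $n$ is even and $(M,g)$ is isometric to $\mathbb{CP}^{n/2}$ with the Fubini--Study metric.
\end{theorem}

By Myers' theorem, this applies to the universal cover of any closed manifold satisfying \eqref{eqn:yau}.

\begin{corollary}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq n_0$ satisfying \eqref{eqn:yau}. If $n$ is odd, or if $\scal<n(n+2)$ at some point, then the universal cover of $M$ is homeomorphic to $S^n$.
\end{corollary}

We now describe earlier work. Gu--Xu \cite{GX} obtained a differentiable sphere theorem from the pointwise inequality $\sec>\scal/(n^2-n+6)$, and Costa--Ribeiro \cite{CR} settled Yau's problem for $n=4$. Li \cite{Li} showed that $\sec>\scal/(n^2-n+12)$ implies positive isotropic curvature. Under that condition, homotopy groups are controlled by the index of harmonic two-spheres, as in Micallef--Moore \cite{MM} and Chow--Wang \cite{CW}, and there is now a classification in every dimension \cite{BT}. Ge \cite{Ge} improved Li's conclusion to positive complex sectional curvature. He also showed that the number $12$ cannot be increased if one wants nonnegative isotropic curvature. So these methods allow $E$ to have scalar curvature up to $12$, while \eqref{eqn:yau} allows $3n$.

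In Yau's range, Ge \cite{Ge} determined the second Betti number, and Li--Matinpour--Petersen determined all Betti numbers. We use the following special case of their result.

\begin{theorem}[{\cite[Theorem 1.5]{LMP}}]\label{thm:LMP}
A closed simply connected Riemannian manifold of dimension $n\geq4$ satisfying \eqref{eqn:yau} is a rational homology sphere or is isometric to $\mathbb{CP}^{n/2}$ with the Fubini--Study metric.
\end{theorem}

Its proof uses the Bochner technique, which does not detect torsion. We will see that torsion forces the volume to be exponentially small, and Theorem \ref{thm} then follows from a lower volume bound. We write $\omega_n$ for the volume of the unit sphere $S^n$.

\begin{theorem}\label{thm:vol}
There is a constant $c>0$ such that, for all sufficiently large $n$, every closed simply connected Riemannian $n$-manifold satisfying \eqref{eqn:yau} has $\vol(M)\geq c\,n^{-3/2}\omega_n$.
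\end{theorem}

In even dimensions, this follows from the Chern--Gauss--Bonnet formula and the sharp algebraic inequality in Proposition \ref{prop:pf}. The odd-dimensional case is the main difficulty. There the Euler characteristic vanishes, and lens spaces show that simple connectivity has to be used. The injectivity radius bounds of Fang--Rong \cite{FR} and Petrunin--Tuschmann \cite{PT} for pinched manifolds with finite $\pi_2$ come from compactness arguments and do not give the dependence on $n$.

We instead pull back Chern's transgression form \cite{Chern} for the bundle $\RR\oplus TM$ by the exponential map. This gives an identity in which the Euler characteristic of the path space takes the place of $\chi(M)$. The leading error term is a priori as large as the main term. However, it carries a factor $\cos t$, where $t$ is the length of a geodesic, and this factor is odd about the typical length $\frac\pi2$. The resulting cancellation is what allows us to reach Yau's constant.

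Several tools are borrowed. Averaging the number of geodesics goes back to Berger--Bott \cite{BB}, and the connection on $\RR\oplus TM$ was used for sphere theorems by Ruh \cite{Ruh}. Expansions of the Gauss--Bonnet integrand about $I$ appear in recent work of Ge--Li--Li \cite{GLL} on total scalar curvature. Proposition \ref{prop:pf} is modeled on the Gaussian description of the Pfaffian \cite{AT} and on duality formulas for random determinants \cite{BH}. Proposition \ref{prop:loop} is in the spirit of Browder \cite{Browder}.

Finally, we state what is not proved here. The number $n_0$ is effective but large, and we do not treat smaller dimensions. We do not determine the diffeomorphism type. We also do not treat the pointwise form of Yau's problem considered in \cite{Ge,LMP}, in which the bound $1$ in \eqref{eqn:yau} is replaced by a function. The constant $n(n+2)$ is optimal for even $n$, but we do not know whether it is optimal for odd $n$.

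\subsection*{Disclosure of AI tools.}
This manuscript, including its proofs, was produced by an AI model.

\section{Counting Geodesics}
In Sections 2--4, $(M,g)$ is closed and simply connected, satisfies \eqref{eqn:yau}, and has dimension $n\geq400$. The letters $C$ and $c$ denote positive constants independent of $n$ and $M$. We fix
\[
L=\frac\pi2+\frac1{100}.
\]
We write $\Av$ for the average over the unit tangent bundle with respect to the Liouville measure, which is invariant under the geodesic flow. For a unit vector $\theta$, let $\gamma$ be the geodesic with $\gamma'(0)=\theta$, and put $\sigma(\theta)=\frac2{3n}\Ric_E(\theta,\theta)$. By a \emph{time average} we mean a function $\bar\sigma(\theta)=\int\sigma(\gamma'(u))\,d\varpi(u)$, where $\varpi$ is a fixed probability measure on $\RR$.

\begin{proposition}\label{prop:moment}
We have $0\leq\sigma\leq1$. If $\bar\sigma_1,\dots,\bar\sigma_k$ are time averages and $q_1,\dots,q_k>0$ satisfy $\sum q_i\leq0.99$, then
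\[
\Av\prod_{i=1}^k(1-\bar\sigma_i)^{-q_in/2}\leq200.
\]
\end{proposition}
\begin{proof}
The difference $\scal_E-2\Ric_E(\theta,\theta)$ is the scalar curvature of $E|_{\theta^\perp}$, so it is nonnegative. Hence the eigenvalues $x_i$ of $\frac2{3n}\Ric_E$ satisfy $0\leq x_i\leq1$ and $\sum x_i\leq2$.

By the inequalities of H\"older and Jensen and the invariance of the Liouville measure, it suffices to bound $\Av(1-\sigma)^{-0.495n}$. The average over one unit sphere is a convex increasing function of $(x_1,\dots,x_n)$, so it is largest at $(1,1,0,\dots,0)$. In that case $\sigma=\theta_1^2+\theta_2^2$ has density $(\frac n2-1)(1-\sigma)^{n/2-2}$, and the average equals $\frac{n/2-1}{0.005n-1}\leq200$.
\end{proof}

We trivialize the normal bundle of $\gamma$ by parallel transport. Let $E(u)\geq0$ be the matrix of $E(\gamma',\cdot,\gamma',\cdot)$ at time $u$, and put $\rho(u)=\tr E(u)=\frac{3n}2\sigma(\gamma'(u))$. Let $J$ be the matrix solution of
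\[
J''+(1+E(u))J=0,\qquad J(0)=0,\quad J'(0)=1.
\]
For $0<t<\pi$, the Dirichlet Green function of $-\frac{d^2}{du^2}-1$ on $[0,t]$ is
\[
G_t(u,u')=\frac{\sin(\min\{u,u'\})\,\sin(t-\max\{u,u'\})}{\sin t}.
\]
Let $K$ be the operator on $L^2([0,t],\RR^{n-1})$ with kernel $E(u)^{1/2}G_t(u,u')E(u')^{1/2}$. It is nonnegative and of trace class, and we denote its eigenvalues by $\mu_\alpha$. We define $W:\RR^{n-1}\to L^2([0,t],\RR^{n-1})$ by $(Wx)(u)=\frac{\sin u}{\sqrt{\sin t}}E(u)^{1/2}x$, and we set
\begin{gather*}
\Delta=\det(1-K),\qquad T=\tr K,\qquad Z=\tr W^*W,\\
D=e^{3T/10},\qquad H=1+\int_0^t\rho\,du.
\end{gather*}
Since $|1-\mu|\leq e^{3\mu/10}$ for $\mu\geq0$, every product of some of the numbers $|1-\mu_\alpha|$ is at most $D$. Moreover, there are time averages $\bar\sigma_1,\bar\sigma_2$ such that
\[
T=\frac{3n}2\tau(t)\,\bar\sigma_1,\qquad Z=\frac{3n}2\beta(t)\,\bar\sigma_2,
\]
where
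\[
\tau(t)=\frac{1-t\cot t}2,\qquad\beta(t)=\frac{t-\sin t\cos t}{2\sin t}.
\]
Both functions increase on $(0,\pi)$, and $\tau(L)<0.51$, $\beta(L)<0.8$.

\begin{proposition}\label{prop:jacobi}
Let $0<t<\pi$. Then $\det J(t)=\Delta\sin^{n-1}t$, and the Morse index of $\gamma|_{[0,t]}$ is the number of $\mu_\alpha>1$. If $\Delta\neq0$, then
\[
B:=\cos t-\sin t\,J'(t)J(t)^{-1}=W^*(1-K)^{-1}W.
\]
If $e_i$ is an orthonormal eigenbasis of $B$ with eigenvalues $b_i$, then for every set $S$ of indices,
\begin{equation}\label{eqn:minor}
|\Delta|\prod_{i\in S}|b_i|\leq D\prod_{i\in S}|We_i|^2.
\end{equation}
\end{proposition}
\begin{proof}
The first two statements are the classical Gelfand--Yaglom formula (see \cite{Forman}) and Birman--Schwinger principle. For the first, replace $E$ by $zE$. For small $z$, variation of constants gives $\partial_z\log\det J_z(t)=-\tr K(1-zK)^{-1}$, and both $\det J_z(t)$ and $\det(1-zK)$ are entire in $z$. For the second, use the inner product $\int(|V'|^2-|V|^2)$ on $H^1_0$. The index form is then represented by $1-K'$, where $K'$ and $K$ have the same nonzero eigenvalues.

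The Jacobi field $V$ with $V(0)=0$ and $V(t)=x$ satisfies $V=\frac{\sin u}{\sin t}x+G_t(EV)$. Therefore
\[
\sqrt{\sin t}\,E^{1/2}V=(1-K)^{-1}Wx,\qquad V'(t)=\cot t\,x-\int_0^t\frac{\sin u}{\sin t}EV\,du.
\]
This gives the formula for $B$. Finally, let $l=|S|$ and $\eta=\bigwedge_{i\in S}We_i$. Then $\Delta\prod_{i\in S}b_i=\langle\eta,\Delta\,\Lambda^l(1-K)^{-1}\eta\rangle$. The eigenvalues of $\Delta\,\Lambda^l(1-K)^{-1}$ are products of some of the numbers $1-\mu_\alpha$, so this operator has norm at most $D$. Since $|\eta|^2\leq\prod_{i\in S}|We_i|^2$, we obtain \eqref{eqn:minor}.
\end{proof}

\begin{proposition}\label{prop:weight}
For $0<t\leq L$, we have $Z\leq2H$ and
\[
\Av\Big[D\,\Big(1+\frac{Z^2}{(n-1)^2}\Big)^{n/2}H^3\Big]\leq C.
\]
\end{proposition}
\begin{proof}
The first claim holds because $\sin^2u\leq2\sin t$ for $0\leq u\leq t\leq L$. For the second, we bound the three factors separately. Since $e^x\leq(1-x)^{-1}$ for $0\leq x<1$, we have $D\leq(1-\bar\sigma_1)^{-0.46n/2}$.

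Next, $Z^2/(n-1)^2\leq\frac32\bar\sigma_2^2$. On $[0,1]$ we have $(1+\frac32x^2)^2(1-x)\leq1$, because $3x(1-x)+\frac94x^3(1-x)\leq\frac34+\frac94\cdot\frac{27}{256}<1$. So the second factor is at most $(1-\bar\sigma_2)^{-0.5n/2}$.

Finally, $H\leq1+3n\bar\sigma_3$ for a time average $\bar\sigma_3$, so $H^3\leq C(1-\bar\sigma_3)^{-0.03n/2}$. Since $0.46+0.5+0.03=0.99$, Proposition \ref{prop:moment} applies.
\end{proof}

Every geodesic of length greater than $\pi$ has index at least $n-1$. For almost every pair $(p,q)$, the points $p$ and $q$ are not conjugate and are not joined by a geodesic of length exactly $\pi$. For such a pair, the number $N_j(p,q)$ of geodesics from $p$ to $q$ of index $j$ is finite for $j\leq n-2$. The loop space $\Omega M$ has the homotopy type of a CW complex with $N_j(p,q)$ cells of dimension $j$ \cite[Theorem 17.3]{Milnor}.

\begin{proposition}\label{prop:count}
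Let $\mathscr R(p,q)$ be the number of geodesics from $p$ to $q$ with at least one of the following properties:
\begin{enumerate}
\item[(a)] the index lies in $[\frac{n-1}4,\frac{n-1}2]$;
\item[(b)] the index is at most $\frac{n-1}2$ and the length is greater than $L$;
\item[(c)] the index is greater than $\frac{n-1}2$ and the length is at most $L$.
\end{enumerate}
Then
\[
\frac1{\vol(M)}\int_M\int_M\mathscr R(p,q)\,dq\,dp\leq Ce^{-cn}\omega_n.
\]
\end{proposition}
\begin{proof}
Let $w_j(t)$ be the average of the function which equals $|\det J(t)|$ if $\gamma|_{[0,t]}$ has index $j$, and $0$ otherwise. By the area formula for $\exp_p$, the geodesics of index $j$ with length in $[t_1,t_2]$ contribute $\omega_{n-1}\int_{t_1}^{t_2}w_j\,dt$ to the left-hand side. Only lengths below $\pi$ occur.

Put $\lambda=0.33/\tau(t)$. We have $|1-\mu|\leq e^{\lambda\mu}$ for $0\leq\mu\leq1$, and $|1-\mu|\leq(e\lambda)^{-1}e^{\lambda\mu}$ for $\mu>1$. Also $\lambda T=0.495n\bar\sigma_1$ and $0.33e>0.897$. Hence Propositions \ref{prop:moment} and \ref{prop:jacobi} give
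\[
w_j(t)\leq200\,\sin^{n-1}t\,\Big(\frac{\tau(t)}{0.897}\Big)^j.
\]
For $t\leq L$ this is at most $200\,(0.6)^j$, which handles (c).

The function $4\tau(t)\sin^2t=1-\cos2t-t\sin2t$ decreases on $[\frac{3\pi}4,\pi]$ and is bounded by $1+\sqrt{1+t^2}$. Hence $\tau(t)\sin^2t\leq0.89$ on $(0,\pi)$, and
\[
w_j(t)\leq200\,(0.995)^j\sin^{n-1-2j}t.
\]
This is at most $Ce^{-cn}$ in cases (a) and (b). Since $\omega_{n-1}\leq C\sqrt n\,\omega_n$, the claim follows after summing over $j$ and decreasing $c$.
\end{proof}

\section{Proof of Theorem \ref{thm:vol}}
Let $V$ be a Euclidean space. We use the commutative algebra $\bigoplus_k\Lambda^kV\otimes\Lambda^kV$ of double forms, in which the factors are multiplied separately. We identify a matrix $X$ with $\sum X_{ik}\,e_i\otimes e_k$, and an algebraic curvature tensor $E$ with $\frac14\sum E_{ijkl}\,(e_i\wedge e_j)\otimes(e_k\wedge e_l)$. Let $[\,\cdot\,]$ denote the top-degree coefficient, so that $[\exp X]=\det X$. Note that $I=\frac12g^2$. We define
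\[
F_E(X)=[\exp(X+E)].
\]
If $X$ has an orthonormal eigenbasis $e_i$ with eigenvalues $x_i$, then
\begin{equation}\label{eqn:expand}
F_E(X)=\sum_S\Big(\prod_{i\in S}x_i\Big)\,F_{E|\operatorname{span}\{e_i:\,i\notin S\}}(0).
\end{equation}
A term of this sum vanishes unless the complement of $S$ has even cardinality.

From now on $a$ is a standard Gaussian vector in $\RR^3$, and $\EE$ denotes expectation. Let $U\subset T_qM$ be a subspace, and let $X$ be a real symmetric matrix on $U$ with orthonormal eigenbasis $e_i$ and eigenvalues $x_i$. Put $r_i=\frac13\Ric_E(e_i,e_i)$. Since $E$ has nonnegative sectional curvature, the Ricci tensor of $E|U$ is at most the restriction of $\Ric_E$. So Proposition \ref{prop:pf} and Hadamard's inequality give
\begin{equation}\label{eqn:pf}
|F_{E|U}(X)|\leq\EE\prod_i(x_i^2+|a|^2r_i)^{1/2},\qquad\text{where }\sum_ir_i\leq n.
\end{equation}
In particular, $|F_E(\lambda g)|\leq\EE(\lambda^2+|a|^2)^{n/2}$ for $\lambda\in\RR$.

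Let $m_j=\int_0^\infty\lambda^je^{-\lambda^2/2}\,d\lambda$. Then $m_{j+1}=jm_{j-1}$ and $\omega_j=(2\pi)^{(j+1)/2}/m_j$. Polar coordinates in $\RR^4$ give
\begin{equation}\label{eqn:gauss}
\int_0^\infty e^{-\lambda^2/2}\,\EE(\lambda^2+|a|^2)^{n/2}\,d\lambda=\frac{m_0m_{n+3}}{m_3}\leq C\min\{n^{3/2}m_n,\ n^2m_{n-1}\}.
\end{equation}

\subsection*{Even dimensions}
Let $n=2k$. The Chern--Gauss--Bonnet formula reads $\chi(M)=(2\pi)^{-k}\int_M[\exp R]$. Since $R=\frac12g^2+E$, the integrand is the mean of $F_E(\lambda g)$ over a standard Gaussian $\lambda\in\RR$. Therefore
\[
|\chi(M)|\leq(2\pi)^{-k}\frac{m_{n+3}}{m_3}\vol(M)=\frac{(k+1)!}{\pi^k}\vol(M),
\]
with equality for $\mathbb{CP}^k$. The right-hand side is at most $Cn^{3/2}\vol(M)/\omega_n$, and $\chi(M)\geq2$ by Theorem \ref{thm:LMP}. This proves Theorem \ref{thm:vol} for even $n$.

\subsection*{Odd dimensions}
Let $n$ be odd. By Theorem \ref{thm:LMP}, $M$ is a rational homology sphere. Define a function on $M$ by
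\[
\psi=(2\pi)^{-(n+1)/2}\int_0^\infty e^{-\lambda^2/2}F_E(\lambda g)\,d\lambda.
\]
By \eqref{eqn:gauss}, we have
\begin{equation}\label{eqn:psi}
|\psi|\leq Cn^{3/2}/\omega_n.
\end{equation}
Thus it suffices to prove that
\begin{equation}\label{eqn:goal}
\Big|\int_M\psi\Big|=1+O(n^{-1/2}).
\end{equation}

\textit{Step 1: The transgression identity.} Let $\mathscr V=\RR e_0\oplus TM$, with the metric connection
\[
\nabla_Xe_0=X,\qquad\nabla_XY=\nabla^g_XY-g(X,Y)\,e_0.
\]
Its curvature annihilates $e_0$ and equals $E$ on $TM$. Fix $p\in M$, and pull $\mathscr V$ back by $\exp_p$ to the closed ball $\mathscr B\subset T_pM$ of radius $L$.

On the unit sphere bundle of $\exp_p^*\mathscr V$, we consider Chern's transgression $n$-form \cite{Chern}. In the notation of Mathai--Quillen \cite{MQ}, it is
\[
\Pi=(2\pi)^{-(n+1)/2}\int_0^\infty e^{-\lambda^2/2}\,\big[v\exp(\lambda\nabla v+E)\big]_{\mathscr V}\,d\lambda.
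\]
Here $v$ is the tautological unit section, and $[\,\cdot\,]_{\mathscr V}$ is the coefficient of the volume element of $\mathscr V$. Up to sign, $\Pi$ restricts to the normalized volume form on each fiber, and $d\Pi$ is the pull-back of the Euler form. The Euler form has degree $n+1>\dim\mathscr B$, so $\Pi$ is closed. Since $n$ is odd, $\Pi$ is invariant under $v\mapsto-v$.

We use polar coordinates $t\theta$ on $\mathscr B$ and write $\nu=\gamma'(t)$. The sections
\[
\xi=\cos t\,e_0-\sin t\,\nu,\qquad\zeta=\sin t\,e_0+\cos t\,\nu
\]
are parallel along rays. If we trivialize $\exp_p^*\mathscr V$ by radial parallel transport, they become $(1,0)$ and $(0,\theta)$ in $\RR\oplus T_pM$. We consider three chains in $\mathscr B\times S^n$.

The first is the section $-e_0=-(\cos t,\sin t\,\theta)$. It covers the ball of radius $L$ about $(-1,0)\in S^n$ exactly once. The second is the section $\xi$, which is constant. The third is the collar
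\[
v_s=\cos s\,e_0-\sin s\,\nu=(\cos(L-s),\sin(L-s)\,\theta),\qquad t=L,\quad L\leq s\leq\pi.
\]
It joins $\xi$ to $-e_0$ over $\partial\mathscr B$, and it covers the complementary ball in $S^n$ exactly once. With suitable orientations, the three chains form a cycle of degree $\pm1$ over $S^n$. So $\Pi$ has integral $\pm1$ over this cycle.

We now compute $\Pi$ on each chain. Since $\nabla e_0$ is the identity, $\Pi$ restricts on the section $-e_0$ to $\exp_p^*(\psi\,d\vol)$.

Next, $\nabla\xi$ vanishes in the radial direction and equals $\cos t\,J-\sin t\,J'$ in the angular directions. Hence $\nabla\xi=B\circ d\exp_p$, where we extend $B$ by $B\nu=0$. Neither $\nabla\xi$ nor $E$ involves $e_0$. So only the component $\cos t\,e_0$ of $\xi$ contributes, and the bracket in $\Pi$ equals $\cos t\,\det J\,F_E(\lambda B)\,dt\,d\theta$.

On the collar, we have $v_s\wedge\partial_sv_s=-e_0\wedge\nu$. The angular derivative of $v_s$ is $\cos s\,J-\sin s\,J'=B_sJ$, where
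\[
B_s=-\alpha_1+\alpha_2B\ \text{ on }\nu^\perp,\qquad\alpha_1=\frac{\sin(s-L)}{\sin L},\quad\alpha_2=\frac{\sin s}{\sin L}.
\]
So the bracket equals $\pm\lambda\det J\,F_{E|\nu^\perp}(\lambda B_s)\,ds\,d\theta$.

These formulas hold where $\det J\neq0$. The conjugate times along each geodesic are isolated, so the formulas, and the estimates below, extend to them by continuity in $t$.

Let $\chi_L(p,q)$ be the sum of $(-1)^{\operatorname{index}}$ over all geodesics from $p$ to $q$ of length at most $L$. The sign of $\det J$ is $(-1)^{\operatorname{index}}$. Averaging over $p$, we therefore obtain
\begin{equation}\label{eqn:identity}
A_1\pm A_2\pm A_3=\pm1,
\end{equation}
where the signs depend only on $n$ and
\begin{align*}
A_1&=\frac1{\vol(M)}\int_M\int_M\psi(q)\,\chi_L(p,q)\,dq\,dp,\\
A_2&=\frac1{\sqrt{2\pi}\,m_{n-1}}\int_0^L\cos t\,\sin^{n-1}t\int_0^\infty e^{-\lambda^2/2}\Av\big[\Delta\,F_E(\lambda B)\big]\,d\lambda\,dt,\\
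A_3&=\frac{\sin^{n-1}L}{\sqrt{2\pi}\,m_{n-1}}\int_L^\pi\int_0^\infty\lambda e^{-\lambda^2/2}\Av\big[\Delta\,F_{E|\nu^\perp}(\lambda B_s)\big]\,d\lambda\,ds.
\end{align*}
In $A_2$ and $A_3$, the curvature tensor is taken at the endpoint $q=\gamma(t)$, with $t=L$ in $A_3$.

\smallskip
\textit{Step 2: The main term.} Since $M$ is a simply connected rational homology sphere, $\Omega M$ is connected and $H_j(\Omega M;\mathbb Q)=0$ for $1\leq j\leq n-2$. Put $k=\frac{n-1}2$. The Morse inequalities in degrees $k-1$ and $k$ give
\[
\Big|\sum_{j\leq k}(-1)^jN_j(p,q)-1\Big|\leq N_k(p,q).
\]
The sum on the left differs from $\chi_L$ only through geodesics of types (b) and (c) in Proposition \ref{prop:count}. Hence $|\chi_L-1|\leq2\mathscr R$ almost everywhere. By \eqref{eqn:psi} and Proposition \ref{prop:count},
\[
A_1=\int_M\psi+O(n^{3/2}e^{-cn}).
\]

\smallskip
\textit{Step 3: The collar.} We have $\alpha_1,\alpha_2\geq0$ and $\alpha_1^2+\alpha_2^2-2\alpha_1\alpha_2\cos L=1$. Since $\cos L<0$, it follows that $\alpha_1^2+\alpha_2^2\leq1$. By \eqref{eqn:pf} and the triangle inequality,
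\[
|F_{E|\nu^\perp}(\lambda B_s)|\leq\EE\prod_{i=1}^{n-1}\Big((\lambda^2\alpha_1^2+|a|^2r_i)^{1/2}+\lambda\alpha_2|b_i|\Big).
\]
We multiply by $|\Delta|$, expand the product, and apply \eqref{eqn:minor} to each term. This replaces $|\Delta|$ by $D$ and $|b_i|$ by $|We_i|^2$. Since $\sum_i|We_i|^2=Z$, the inequality of arithmetic and geometric means and the Cauchy--Schwarz inequality give
\begin{align*}
|\Delta\,F_{E|\nu^\perp}(\lambda B_s)|&\leq D\,\EE\Big(\Big(\lambda^2\alpha_1^2+\frac{n|a|^2}{n-1}\Big)^{1/2}+\frac{\lambda\alpha_2Z}{n-1}\Big)^{n-1}\\
&\leq C\,D\Big(1+\frac{Z^2}{(n-1)^2}\Big)^{n/2}\EE(\lambda^2+|a|^2)^{(n-1)/2}.
\end{align*}
By Proposition \ref{prop:weight} and \eqref{eqn:gauss}, we obtain $|A_3|\leq Cn^2\sin^{n-1}L=O(e^{-cn})$.

\smallskip
\textit{Step 4: The terms of degree at least three in $B$.} Since $n$ is odd, only sets $S$ of odd cardinality contribute to \eqref{eqn:expand}. We write
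\[
F_E(\lambda B)=\lambda\langle\mathscr G,B\rangle+F_{\geq3}(\lambda B),
\]
where $\mathscr G$ is the symmetric tensor on $M$ with $\langle\mathscr G,X\rangle=[X\exp E]$, and $F_{\geq3}$ collects the terms with $|S|\geq3$. We extend $W$ by $W\nu=0$. For every $z\geq1$, the relations \eqref{eqn:minor}, \eqref{eqn:expand} and \eqref{eqn:pf} give
\begin{align*}
|\Delta\,F_{\geq3}(\lambda B)|&\leq z^{-3}D\,\EE\prod_{i=1}^n\big(z\lambda|We_i|^2+|a|\sqrt{r_i}\big)\\
&\leq z^{-3}D\,\EE\Big(\frac{z\lambda Z}n+|a|\Big)^n\\
&\leq z^{-3}D\Big(1+\frac{z^2Z^2}{n^2}\Big)^{n/2}\EE(\lambda^2+|a|^2)^{n/2}.
\end{align*}
If $Z=0$, the left-hand side vanishes. Otherwise we take $z=\max\{1,\sqrt n/Z\}$. Then $z^{-3}\leq n^{-3/2}Z^3$, and $(1+z^2Z^2/n^2)^{n/2}\leq e^{1/2}(1+Z^2/n^2)^{n/2}$. By Proposition \ref{prop:weight} and \eqref{eqn:gauss}, the contribution of $F_{\geq3}$ to $A_2$ is at most
\[
Cn^{-3/2}\cdot n^2\int_0^L|\cos t|\sin^{n-1}t\,dt\leq Cn^{-1/2}.
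\]

\smallskip
\textit{Step 5: The linear term.} For a unit vector $e$, we have $\mathscr G(e,e)=F_{E|e^\perp}(0)$. So \eqref{eqn:pf} gives
\[
|\mathscr G(e,e)|\leq\Big(\frac n{n-1}\Big)^{(n-1)/2}\EE|a|^{n-1}\leq Cm_{n+1}=Cn\,m_{n-1}.
\]
Thus $\hat{\mathscr G}=\mathscr G/(n\,m_{n-1})$ has operator norm at most $C$. Since $m_1=1$, the remaining part of $A_2$ is
\begin{equation}\label{eqn:linear}
\frac n{\sqrt{2\pi}}\int_0^L\cos t\,\sin^{n-1}t\;h(t)\,dt,\qquad h(t)=\Av\big[\Delta\,\langle\hat{\mathscr G},B\rangle\big].
\end{equation}
By \eqref{eqn:minor} and Proposition \ref{prop:weight}, we have $|h|\leq C\Av(DZ)\leq C$. We claim that
\begin{equation}\label{eqn:lipschitz}
|h(t)-h(t')|\leq C|t-t'|\qquad\text{for }\pi-L\leq t'\leq t\leq L.
\end{equation}

Using the invariance of the Liouville measure, we parametrize geodesics by their terminal vector $\nu\in T_qM$, and we measure $u$ backwards from $q$. Then $\hat{\mathscr G}$ and $E(u)$ do not depend on $t$. We regard $K=K_t$ and $W=W_t$ as operators into $L^2([0,L],\RR^{n-1})$, extending them by zero for $u>t$. In the new parameter, $K_t$ is given by the same formula as before, and
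\[
(W_tx)(u)=\frac{\sin(t-u)}{\sqrt{\sin t}}E(u)^{1/2}x\qquad\text{for }u\leq t.
\]
Put $Y_t=W_t\hat{\mathscr G}W_t^*$. In the rest of this step, $D$ and $H$ refer to the segment of length $L$, and $\|\cdot\|_1$ is the trace norm.

The kernel $G_t$ vanishes when $u=t$ or $u'=t$, and $\partial_tG_t=\sin u\sin u'/\sin^2t$ on $[0,t]^2$ is a nonnegative kernel. Hence
\[
0\leq K_{t'}\leq K_t\leq K_L,\qquad\|K_t-K_{t'}\|_1\leq C|t-t'|H.
\]
The formula for $W_t$ gives $\|Y_t\|_1\leq CH$ and $\|Y_t-Y_{t'}\|_1\leq C|t-t'|H$.

By Proposition \ref{prop:jacobi}, we have $\Delta\langle\hat{\mathscr G},B\rangle=\Psi(K_t,Y_t)$, where
\[
\Psi(K,Y)=\frac d{dz}\Big|_{z=0}\det(1-K+zY).
\]
Suppose that $0\leq K\leq K_L$. In an eigenbasis of $K$, we have
\begin{align*}
\Psi(K,Y)&=\sum_\alpha Y_{\alpha\alpha}\prod_{\kappa\neq\alpha}(1-\mu_\kappa),\\
\partial_K\Psi(K,Y)\,\dot K&=-\sum_{\alpha\neq\beta}\big(Y_{\alpha\alpha}\dot K_{\beta\beta}-Y_{\alpha\beta}\dot K_{\beta\alpha}\big)\prod_{\kappa\neq\alpha,\beta}(1-\mu_\kappa).
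\end{align*}
These are bounded in absolute value by $D\|Y\|_1$ and $2D\|Y\|_1\|\dot K\|_1$, respectively. Integrating along the line segment from $K_{t'}$ to $K_t$, we obtain
\[
|\Psi(K_t,Y_t)-\Psi(K_{t'},Y_{t'})|\leq C|t-t'|DH^2.
\]
Now \eqref{eqn:lipschitz} follows from Proposition \ref{prop:weight}.

The interval $[0,\pi-L]$ contributes at most $C\sin^nL$ to \eqref{eqn:linear}. The function $\cos t\,\sin^{n-1}t$ has integral zero over $[\pi-L,L]$, so on this interval we may replace $h(t)$ by $h(t)-h(\frac\pi2)$. By \eqref{eqn:lipschitz}, this interval contributes at most
\[
Cn\int_0^\pi\cos^2t\,\sin^{n-1}t\,dt\leq Cn^{-1/2}.
\]
Together with Step 4, this gives $A_2=O(n^{-1/2})$. Substituting this and the results of Steps 2 and 3 into \eqref{eqn:identity}, we obtain \eqref{eqn:goal}. Theorem \ref{thm:vol} is proved. \qed

\section{Proof of Theorem \ref{thm}}
The last ingredient is that torsion in the homology of $M$ produces loop space homology in the range of indices covered by Proposition \ref{prop:count}.

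\begin{proposition}\label{prop:loop}
Suppose that $M$ is a rational homology sphere but not a homotopy sphere. Then there are a prime $\ell$ and an integer $j\in[\frac{n-1}4,\frac{n-1}2]$ such that $H_j(\Omega M;\mathbb F_\ell)\neq0$.
\end{proposition}
\begin{proof}
Let $k\geq2$ be the least positive integer with $H_k(M;\mathbb Z)\neq0$. This group is finite, and by Poincar\'e duality it is isomorphic to $H_{n-k-1}(M;\mathbb Z)$. Hence $k\leq\frac{n-1}2$. Choose a prime $\ell$ dividing its order, and put $d_j=\dim H_j(\Omega M;\mathbb F_\ell)$. By the Hurewicz theorem, $H_{k-1}(\Omega M;\mathbb Z)\cong H_k(M;\mathbb Z)$. So both $d_{k-1}$ and $d_k$ are nonzero.

Put $y=\frac{n-1}4$, and suppose that $d_j=0$ for all $j\in[y,2y]$. Then $k<y$. Moreover, $\mathscr A=\bigoplus_{j<y}H_j(\Omega M;\mathbb F_\ell)$ is closed under the Pontryagin product. It is therefore a finite-dimensional connected cocommutative Hopf algebra, and it is nonzero in some odd degree.

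By Borel's theorem \cite[Theorem 7.11]{MiMo}, the dual of $\mathscr A$ is, as an algebra, a tensor product of algebras with one generator each. One of these generators has odd degree. Its height is $2$ if $\ell$ is odd, and a power of $2$ if $\ell=2$. So the corresponding factor has Euler characteristic zero, and hence $\sum_{j<y}(-1)^jd_j=0$.

On the other hand, $H_j(\Omega M;\mathbb Z)$ is finite for $1\leq j\leq n-2$. Put $f_0=0$, and $f_j=\dim(H_j(\Omega M;\mathbb Z)\otimes\mathbb F_\ell)$ for $j\geq1$. The universal coefficient theorem gives $d_j=f_j+f_{j-1}$ for $1\leq j\leq n-2$. For $l=\lceil y\rceil$ we have $f_l\leq d_l=0$. Therefore
\[
\sum_{j<y}(-1)^jd_j=\sum_{j=0}^l(-1)^jd_j=1+(-1)^lf_l=1,
\]
which is a contradiction.
\end{proof}

We can now prove Theorem \ref{thm}. By Theorem \ref{thm:LMP}, we may assume that $M$ is a rational homology sphere. Suppose that it is not a homotopy sphere, and let $j$ be as in Proposition \ref{prop:loop}. Then $\mathscr R(p,q)\geq N_j(p,q)\geq1$ for almost every $(p,q)$. So Proposition \ref{prop:count} gives $\vol(M)\leq Ce^{-cn}\omega_n$, which contradicts Theorem \ref{thm:vol} if $n$ is large. Thus $M$ is a homotopy sphere, and by Smale's theorem \cite{Smale} it is homeomorphic to $S^n$. \qed

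\appendix
\section{A Sharp Inequality for Pfaffians}
We keep the notation $F_E(X)=[\exp(X+E)]$ from Section 3, and $a$ is again a standard Gaussian vector in $\RR^3$. The following inequality holds in every dimension. It is an equality when $I+E$ is the Fubini--Study curvature tensor and $X$ is a multiple of the identity.

\begin{proposition}\label{prop:pf}
Let $E$ be an algebraic curvature tensor on $\RR^d$ with nonnegative sectional curvature, and put $r=\frac13\Ric_E$. Then for every real symmetric matrix $X$,
\[
|F_E(X)|\leq\EE\det(X^2+|a|^2r)^{1/2}.
\]
\end{proposition}
\begin{proof}
For symmetric matrices $P$, we define
\[
\Phi(P)_{jl}=\sum_{i,k}E_{ijkl}P_{ik},\qquad Q(P)=\tr(P\,\Phi(P)).
\]
The operator $\Phi$ is self-adjoint for the Hilbert--Schmidt inner product.

\textit{Step 1.} Let $E$ be any algebraic curvature tensor for which $\Phi$ has norm at most $3$. We show that
\begin{equation}\label{eqn:isotropic}
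|F_E(X)|\leq\EE\det(X^2+|a|^2)^{1/2}.
\end{equation}
Let $P_\alpha$ be an orthonormal basis of real symmetric matrices with $\Phi(P_\alpha)=3q_\alpha P_\alpha$, so that $|q_\alpha|\leq1$. Let $x_\alpha,y_\alpha$ be independent standard Gaussians, and consider the complex symmetric matrix
\[
A=\sum_\alpha\big(\sqrt{1+q_\alpha}\,x_\alpha+i\sqrt{1-q_\alpha}\,y_\alpha\big)P_\alpha.
\]
Its covariances are
\[
\EE A_{ik}A_{jl}=\tfrac13(E_{ijkl}+E_{ilkj}),\qquad\EE A_{ik}\bar A_{jl}=\delta_{ij}\delta_{kl}+\delta_{il}\delta_{jk}.
\]
The first Bianchi identity gives $\EE(A_{ik}A_{jl}-A_{il}A_{jk})=E_{ijkl}$. This says that $\frac12\EE A^2=E$ in the algebra of double forms. By Wick's formula, $\EE\exp A=\exp E$ in this algebra, and hence
\[
F_E(X)=\EE\det(X+A).
\]
For every complex symmetric $P$ we have $|Q(P)|\leq3|P|^2$. With ordinary matrix products, we also have
\[
\EE(\tr PA)^2=\tfrac23Q(P),\qquad\EE\tr(PAPA)=-\tfrac13Q(P),\qquad\EE|\tr PA|^2=2|P|^2.
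\]

For a complex symmetric matrix $Y$ and a point $b\in\RR^3$, put $w=|b|^2$ and
\[
f(Y,b)=\det(Y^*Y+w)^{1/2}.
\]
For $b\neq0$, let $N=(Y^*Y+w)^{-1}$ and $P=NY^*$. Then $P$ is symmetric, $1-YNY^*=w\bar N$, and $|P|^2=\tr N-w\tr N^2$. The second derivative of $f$ in the direction $A$ is given by
\[
\frac{D_Y^2f(A,A)}f=(\re\tr PA)^2-\re\tr(PAPA)+w\tr(NA^*\bar NA).
\]
Taking the expectation in $A$ with $Y$ and $b$ fixed, we obtain
\begin{align*}
\frac{\EE\,D_Y^2f(A,A)}f&=\tfrac23\re Q(P)+|P|^2+w(\tr N)^2+w\tr N^2\\
&\leq3\tr N+w(\tr N)^2-2w\tr N^2.
\end{align*}
The last expression equals $(4w\,\partial_w^2f+6\,\partial_wf)/f=\Delta_bf/f$, where $\Delta_b$ is the Laplacian on $\RR^3$.

Now take $A$ and $a$ independent, and let
\[
\varphi(t)=\EE f\big(X+\sqrt t\,A,\sqrt{1-t}\,a\big),\qquad0\leq t\leq1.
\]
The function $f$ is continuous and has polynomial growth. Its first and second derivatives are bounded by constant multiples of $f/|b|$ and $f/|b|^2$, and $|b|^{-2}$ is locally integrable on $\RR^3$. So Gaussian integration by parts is valid, and the inequality above gives $\varphi'\leq0$ on $(0,1)$. Therefore $|F_E(X)|\leq\varphi(1)\leq\varphi(0)$, which is \eqref{eqn:isotropic}.

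\textit{Step 2.} Suppose now that $E$ has nonnegative sectional curvature. Replacing $E$ by $E+\varepsilon I$ and letting $\varepsilon\to0$, we may assume that $r>0$. (The case $d=1$ is trivial.) Let $\Gamma=r^{-1/4}$, and define
\[
\tilde E=E(\Gamma\,\cdot,\Gamma\,\cdot,\Gamma\,\cdot,\Gamma\,\cdot),\qquad\tilde X=\Gamma X\Gamma.
\]
Then $F_E(X)=\det r^{1/2}\,F_{\tilde E}(\tilde X)$, and the operator associated with $\tilde E$ is $\tilde\Phi(P)=\Gamma\,\Phi(\Gamma P\Gamma)\,\Gamma$.

Since $\Phi(vv^T)=E(v,\cdot,v,\cdot)\geq0$ for all $v\in\RR^d$, the operator $\tilde\Phi$ preserves the cone of nonnegative matrices. Also $\tilde\Phi(r^{1/2})=3r^{1/2}$. Consequently $\frac13\tilde\Phi$ preserves the set $\{P:-r^{1/2}\leq P\leq r^{1/2}\}$, which is a bounded neighborhood of $0$. So all eigenvalues of $\frac13\tilde\Phi$ lie in $[-1,1]$. Since $\tilde\Phi$ is self-adjoint, Step 1 applies to $\tilde E$, and we obtain
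\[
|F_E(X)|\leq\det r^{1/2}\;\EE\big|\det(\tilde X+i|a|)\big|=\EE\big|\det(X+i|a|r^{1/2})\big|.
\]

Finally, let $X_1,X_2$ be real symmetric matrices. The two nonnegative Hermitian matrices $X_1^2+X_2^2\pm i(X_1X_2-X_2X_1)$ both have determinant $|\det(X_1+iX_2)|^2$. By the concavity of $\log\det$, this number is at most $\det(X_1^2+X_2^2)$. Taking $X_1=X$ and $X_2=|a|r^{1/2}$ completes the proof.
\end{proof}

\end{document}
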